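\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\epsilon}
\newcommand{\cB}{\overline{B}}

\title{Contractibility, stabilization, and H\"older parametrization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

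\begin{abstract}
We prove that a topological $m$-manifold $M\subset\R^n$ is linearly locally contractible (LLC) if and only if $M\times\R^{2m+12}$ has bi-H\"older coordinates at all locations and small scales, quantitatively. Thus, after multiplication by a Euclidean factor, coordinates like those in Reifenberg's theorem exist with no assumption on flatness, curvature, or measure. As an application, if $M$ is any doubling LLC metric $m$-sphere, then $M\times\R^{2m+12}$ is bi-H\"older homeomorphic to $\mathbb{S}^m\times\R^{2m+12}$. Known examples show that the factor cannot be omitted and that ``bi-H\"older'' cannot be replaced by ``quasisymmetric''.
\end{abstract}

\maketitle

\section{Introduction}

A recurring problem in geometric measure theory and in analysis on metric spaces is to decide when a manifold has \emph{coordinates with bounds}. Two kinds of hypotheses are common. One is flatness, which asks that the set be close to a plane in every small ball. The other is quantitative topology, which only forbids features such as cusps, thin necks, and small handles. This paper is about what the second kind of hypothesis gives by itself.

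We begin with the hypothesis and the conclusion that we have in mind.

\begin{definition}
Let $C\geq1$ and $R>0$. A metric space $E$ is \emph{$(C,R)$-linearly locally contractible}, or \emph{$(C,R)$-LLC}, if every ball $B(x,r)$ of $E$ with $r<R$ can be contracted to a point inside $B(x,Cr)$.
\end{definition}

\begin{definition}\label{def:holder}
A set $E\subset\R^n$ is a \emph{uniformly H\"older $m$-manifold}, with constants $(\alpha,H,R)$, if for all $p\in E$ and $0<r<R$ there is a homeomorphism $F$ of $E\cap B(p,r)$ onto an open subset of $\R^m$ such that
\begin{equation}\label{eq:holder}
\frac1H\left(\frac{|a-b|}{r}\right)^{1/\alpha}\leq |F(a)-F(b)|\leq H\left(\frac{|a-b|}{r}\right)^{\alpha}
\end{equation}
for all $a,b\in E\cap B(p,r)$.
\end{definition}

Here are some of the known parametrization theorems.
\begin{itemize}
\item By Reifenberg's theorem \cite{Reifenberg}, a closed set that is sufficiently close to an $m$-plane in every small ball is a uniformly H\"older $m$-manifold.
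\item In low dimensions, flatness can be replaced by the LLC condition. Doubling LLC circles \cite{TV80} and Ahlfors $2$-regular LLC $2$-spheres \cite{BK} have quasisymmetric, and hence bi-H\"older, parametrizations.
\item In higher dimensions, the known results require some smallness or some control of curvature. David and Vellis \cite{DV} show that on LLC manifolds unilateral flatness implies bilateral flatness, and deduce that compact LLC manifolds with finite supercritical Menger energy are $C^{1,\alpha}$. Huang, Bian, and Li \cite{HBL} construct quasisymmetric parametrizations of chord-arc hypersurfaces with small constant.
\end{itemize}

For general LLC manifolds of dimension at least $3$, the literature consists mostly of counterexamples. Semmes \cite{Semmes} used the Whitehead continuum to build smooth $3$-manifolds in $\R^4$, with common LLC and Ahlfors regularity constants, that converge to a set which is not a manifold. Consequently, these constants do not control \emph{any} modulus of continuity for charts and their inverses. Related examples in all dimensions $m\geq3$ appear in \cite{PV, DV}.

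In topology, the standard remedy for singularities of this kind is to multiply by a Euclidean factor \cite{AR, Daverman}. Heinonen and Wu \cite{HW} and Pankka and Wu \cite{PW} studied this remedy in the quasisymmetric category and found that it can fail. Our main theorem is that in the H\"older category it always succeeds, with a factor that depends only on the dimension.

\begin{theorem}\label{thm:main}
Let $m\geq1$, let $k=2m+12$, and let $M$ be a closed subset of $\R^n$ that is a topological $m$-manifold. The following are equivalent.
\begin{enumerate}[(i)]
\item $M$ is LLC.
\item $M\times\R^k$ is a uniformly H\"older $(m+k)$-manifold.
\end{enumerate}
More precisely, if $M$ is $(C,R)$-LLC, then (ii) holds with constants $(\alpha,H,R/H)$, where $\alpha$ and $H$ depend only on $C$ and $n$.
\end{theorem}

We deduce Theorem \ref{thm:main} from a statement about abstract metric manifolds, Theorem \ref{thm:abstract} below. No dimension is excluded, and the Hausdorff dimension of $M$ may exceed $m$.

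The form of the conclusion cannot be improved in either of the two obvious ways. The examples of Semmes show that the theorem is false with $k=0$. Moreover, for no $k$ can the charts be required to be quasisymmetric. This fails already when $M$ is a snowflake curve \cite{Tukia}, and Ahlfors regular examples are given in \cite{HW, PW}.

On the other hand, our constants come from compactness arguments and are not effective, and the value of $k$ is surely not the best possible. We leave the following open.

\begin{question}
Does Theorem \ref{thm:main} hold with $k=2$? If $m\geq5$ and all weak tangents of $M$ are manifolds, does it hold with $k=0$?
\end{question}

\subsection{Metric spheres and generalized manifolds}

The quasisymmetric uniformization problem asks which metric spheres are quasisymmetrically equivalent to $\mathbb{S}^m$. We do not solve that problem, but the global form of Theorem \ref{thm:main} shows that its stable H\"older analogue has no counterexamples among doubling LLC spaces. Call a homeomorphism \emph{bi-H\"older} if it and its inverse satisfy a H\"older condition for all pairs of points closer than some fixed distance.

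\begin{theorem}\label{thm:global}
Let $M$ be a doubling LLC metric space that is homeomorphic to a compact Riemannian $m$-manifold $M_0$, for example to $\mathbb{S}^m$. Then $M\times\R^{2m+12}$ is bi-H\"older homeomorphic to $M_0\times\R^{2m+12}$.
\end{theorem}

In particular, this applies to the non-parametrizable spheres of \cite{PV, DV}.

The LLC condition is preserved by products with Euclidean spaces. Hence Theorem \ref{thm:main} also applies to sets that are not manifolds, and shows that the only obstruction to stable H\"older coordinates is the topological one.

\begin{corollary}\label{cor:factor}
Let $E\subset\R^n$ be closed and LLC. Then $E\times\R^k$ is a uniformly H\"older manifold for some $k$ if and only if $E\times\R^l$ is a topological manifold for some $l$.
\end{corollary}

By theorems of Edwards and Daverman \cite{Edwards, Daverman}, the second condition holds for every resolvable homology manifold. Corollary \ref{cor:factor} may be read as a version of their result with a power modulus of continuity.

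\subsection{The method}

Following Grove, Petersen, and Wu \cite{GPW}, we first use controlled topology and compactness to obtain charts on $M\times\R^4$ with \emph{some} scale-invariant modulus of continuity. We then replace the metric, at each scale, by a Riemannian metric of bounded geometry. This step adapts the finiteness arguments of Cheeger and Kister \cite{CK} and of Tukia and V\"ais\"al\"a \cite{TV81} to the smooth category.

At this point one would like to compose maps between consecutive scales, as in \cite{Reifenberg} and \cite[Appendix 1]{CC}. Each such map sends unit balls to sets of small diameter. Without flatness, however, its derivative may be huge, and bounds on diameters do not improve under composition.

The main new step, Proposition \ref{prop:torus}, turns a bound on diameters into a bound on derivatives. It does so by moving all the large derivatives into additional Euclidean directions, where they can be removed by rescaling. The construction uses an immersion of the punctured torus, a device introduced for another purpose by Kirby \cite{Kirby}. The idea of tilting a set into an additional direction in order to shrink it is familiar from decomposition theory; see \cite{AR}.

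\subsection{Outline of the paper}
Section \ref{sec:prelim} collects the results from topology that we use. In Section \ref{sec:limits} we construct charts with a common modulus of continuity, and in Section \ref{sec:bg} we construct the Riemannian metrics. Section \ref{sec:torus} contains the torus construction and is independent of the topological results. Theorems \ref{thm:main} and \ref{thm:global} are proven in Section \ref{sec:proof}.

\section{Notation and preliminaries}\label{sec:prelim}

Open and closed balls are denoted by $B(x,r)$ and $\cB(x,r)$. Manifolds are second countable and have no boundary, but they need not be connected. Distances may be infinite, and different summands of a disjoint union are at infinite distance. If $U$ is an open subset of a metric space $X$, we set
\[ U^\e=\{x\in U:\dist(x,X\setminus U)>\e\}. \]

\begin{definition}
A family of embeddings $u_i\colon X_i\to Y_i$ between metric spaces is \emph{uniform} if, for all sequences of indices $i_\nu$ and points $a_\nu,b_\nu\in X_{i_\nu}$,
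\[ \dist(a_\nu,b_\nu)\to0 \quad\text{if and only if}\quad \dist(u_{i_\nu}(a_\nu),u_{i_\nu}(b_\nu))\to0. \]
\end{definition}

In other words, the maps and their inverses have a common modulus of continuity at small distances. We use the same word for a single map. Restrictions, inverses, and compositions of uniform families are uniform.

Closed subsets of Euclidean space converge in the local Hausdorff sense, as in \cite[Section 2]{DV}. The closed sets containing the origin form a compact metrizable space. A \emph{homology $m$-manifold} is a Euclidean neighborhood retract with the local integral homology of $\R^m$.

\begin{lemma}\label{lem:limit}
Given $C$ and $n$, there are $s,\Lambda>0$ with the following property. If $E\subset\R^n$ is a limit of closed sets that are $(C,1)$-LLC $m$-manifolds, then $E$ is a homology $m$-manifold, and there is a retraction $\rho_E$ of the $s$-neighborhood of $E$ onto $E$ with $|\rho_E(x)-x|\leq\Lambda\dist(x,E)$.
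\end{lemma}

Indeed, $E$ is a homology manifold and is LLC, quantitatively, by \cite[Proposition 2.19]{GCD}, and the retraction is given by \cite[Section 13]{Borsuk}. See \cite[Section 3]{DV}, where it is explained that no regularity of measure is needed.

Let $Z$ be a locally compact metric space and let $V\subset Z$ be open with compact closure. A map $f\colon N\to Z$ is a \emph{$\delta$-equivalence over $V$} if $f^{-1}(\overline V)$ is compact and there is a map $g\colon V\to N$ with the following two properties. The map $f\circ g$ is homotopic to the inclusion of $V$ by a homotopy whose tracks have diameter less than $\delta$. The map $g\circ f$ is homotopic to the inclusion of $f^{-1}(V)$ by a homotopy whose tracks have $f$-images of diameter less than $\delta$.

\begin{theorem}[Quinn, Daverman, Edwards]\label{thm:recognition}
Let $E$ be a homology $m$-manifold, $m\geq1$, and let $Z=E\times\R^4$. Suppose that every point of $Z$ has a neighborhood $V$ such that, for every $\delta>0$, some $(m+4)$-manifold maps to $Z$ by a $\delta$-equivalence over $V$. Then $Z$ is a topological manifold.
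\end{theorem}

This combines three results, as in \cite{GPW}. Quinn's obstruction to resolving a component of $Z$ is a controlled surgery obstruction that can be computed over any nonempty open subset, and it vanishes when there are arbitrarily fine equivalences from manifolds over that subset \cite{Quinn83, Quinn87}. (The spaces in \cite{GPW} are compact, but since the obstruction is local this plays no role here.) Thus $Z$ is resolvable. It has the disjoint disks property by \cite{Daverman}, and so it is a manifold by \cite{Edwards}.

\begin{theorem}[Chapman--Ferry \cite{CF}]\label{thm:CF}
Let $Z$ be a $d$-manifold with a metric, $d\geq5$, let $V\subset Z$ be open with compact closure, let $K\subset V$ be compact, and let $\e>0$. There is $\delta>0$ such that if $N$ is a $d$-manifold and $f\colon N\to Z$ is a $\delta$-equivalence over $V$, then $f|_{f^{-1}(K)}$ is within distance $\e$ of an embedding.
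\end{theorem}

This is the local form of the $\alpha$-approximation theorem. It is what the handle-by-handle proof in \cite{CF} gives, since each step there uses the hypothesis only over a neighborhood of one handle.

\begin{theorem}[Edwards--Kirby {\cite[Theorem 5.1]{EK}}]\label{thm:EK}
Let $U,O\subset\R^d$ be open, let $K\subset U$ be compact, and let $A\subset O$ be closed in $\R^d$. To each embedding $u\colon U\to\R^d$ in some compact-open neighborhood of the inclusion one can assign, continuously, a homeomorphism $w$ of $\R^d$ that is supported in a fixed compact subset of $U$ and equals $u$ on $K$. The inclusion is assigned the identity, and if $u=\id$ on $O\cap U$, then $w=\id$ on $A$.
\end{theorem}

Call two smooth structures on a manifold \emph{equivalent rel $D$} if there are diffeomorphisms between them that fix $D$ pointwise and are arbitrarily close to the identity.

\begin{theorem}[Kirby--Siebenmann \cite{KS}]\label{thm:KS}
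Let $d\geq5$.
\begin{enumerate}[(a)]
\item Any two smooth structures on an open ball of $\R^d$ are equivalent rel $\emptyset$.
\item Let $D\subset\R^d$ be a closed polyhedron with bounded complement. A family of smooth structures on $\R^d$ that agree near $D$ falls into finitely many equivalence classes rel $D$.
\end{enumerate}
\end{theorem}

Indeed, concordant structures are equivalent \cite[Essay I, Theorem 4.1]{KS}, concordance classes correspond to relative homotopy classes of maps into $\mathrm{TOP}/\mathrm{O}$ \cite[Essay IV, Theorem 10.1]{KS}, and this space is connected with finite homotopy groups \cite[Essay V, Section 5]{KS}.

\section{Limits of LLC manifolds}\label{sec:limits}

In this section we obtain charts with a common, but unspecified, modulus of continuity. Fix $m$, $n$, and $C$, and set $d=m+4$. Let $\mathcal M$ be the collection of all closed subsets of $\R^n$ that contain the origin and are $(C,1)$-LLC $m$-manifolds.

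\begin{proposition}\label{prop:charts}
There are $c_0\in(0,1)$ and a uniform family of embeddings
\[ \phi_M\colon (M\times\R^4)\cap\cB(0,c_0)\to\R^d,\qquad M\in\mathcal M, \]
whose images lie in a fixed ball.
\end{proposition}

Let $\mathcal F$ be the closure of $\{M\times\R^4:M\in\mathcal M\}$ in the space of closed subsets of $\R^{n+4}$. It is compact, and its elements have the form $E\times\R^4$ with $E$ as in Lemma \ref{lem:limit}.

\begin{lemma}\label{lem:stability}
Every $Z\in\mathcal F$ is a topological $d$-manifold. Moreover, given $Z\in\mathcal F$ and $\e>0$, every $Y\in\mathcal F$ sufficiently close to $Z$ admits an embedding $e\colon Y\cap\cB(0,1)\to Z$ with $|e(y)-y|<\e$ for all $y$.
\end{lemma}

\begin{proof}
Each $Y\in\mathcal F$ has a retraction $\rho_Y$ as in Lemma \ref{lem:limit}. Fix $T\geq3$ and let $V=Z\cap B(0,T)$. Suppose that, inside $B(0,T+3)$, each of $Y$ and $Z$ lies within a small distance $\eta$ of the other. Let $f$ be the restriction of $\rho_Z$ to $Y\cap B(0,T+2)$, and let $g=\rho_Y|_V$. Then $f^{-1}(\overline V)$ is compact, and the homotopies
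\[ \rho_Z\big((1-t)z+tg(z)\big)\quad\text{and}\quad \rho_Y\big((1-t)y+tf(y)\big) \]
move points by $O(\eta)$. So $f$ is an $O(\eta)$-equivalence over $V$.

Taking $Y=M\times\R^4$ with $M\in\mathcal M$, we see from Theorem \ref{thm:recognition} that $Z$ is a manifold. The second claim now follows from Theorem \ref{thm:CF} with $K=Z\cap\cB(0,2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:charts}]
Let $\mathcal C$ be the Banach space of continuous maps from the closed unit ball of $\R^{n+4}$ to $\R^d$, and let
\[ \mathcal E=\{(Y,\phi,c)\in\mathcal F\times\mathcal C\times(0,1):\phi\text{ is injective on }Y\cap B(0,c)\}. \]
A triple fails to be in $\mathcal E$ exactly when, for some $i\in\N$, there are $a,b\in Y$ with $|a|,|b|\leq c-1/i$, $|a-b|\geq1/i$, and $\phi(a)=\phi(b)$. For each $i$ this is a closed condition. Hence $\mathcal E$ is a $G_\delta$ set, and it is completely metrizable.

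The projection $\mathcal E\to\mathcal F$ is onto, by Lemma \ref{lem:stability} and the Tietze extension theorem. We claim that it is open. Let $(Z,\phi,c)\in\mathcal E$, let $\e$ be small, and let $Y$ and $e$ be as in Lemma \ref{lem:stability}. On $Y\cap\cB(0,c-\e)$, the map $\phi\circ e$ is injective and uniformly close to $\phi$. It therefore extends to some $\phi'\in\mathcal C$ close to $\phi$. Then $(Y,\phi',c-\e)$ is a point of $\mathcal E$ close to $(Z,\phi,c)$, which proves the claim.

Under a continuous open surjection from a complete metric space onto a Hausdorff space, every compact set is the image of a compact set \cite[Corollary 1.2]{Michael}. So some compact $\mathcal E_0\subset\mathcal E$ projects onto $\mathcal F$. Let $c_0$ be half of the least value of $c$ on $\mathcal E_0$, and for each $M\in\mathcal M$ let $\phi_M$ be given by a triple in $\mathcal E_0$ lying over $M\times\R^4$.

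To check uniformity, consider triples $(Y_\nu,\phi_\nu,c_\nu)\in\mathcal E_0$ and points $a_\nu,b_\nu\in Y_\nu\cap\cB(0,c_0)$. Every subsequence has a further subsequence along which these converge, say to $(Y,\phi,c)\in\mathcal E_0$ and $a,b\in Y\cap B(0,c)$. Since $\phi(a)=\phi(b)$ if and only if $a=b$, the family is uniform.
\end{proof}

\section{Uniform manifolds and bounded geometry}\label{sec:bg}

We now pass from charts with a common modulus of continuity to Riemannian metrics.

\begin{definition}
A $d$-manifold $X$ with a metric is a \emph{uniform manifold} if, for some $\rho>0$, the balls $\cB(x,\rho)$, $x\in X$, are compact and admit a uniform family of embeddings into a fixed ball of $\R^d$.
\end{definition}

A complete Riemannian manifold $N$ has \emph{bounded geometry} if its injectivity radius is positive and its curvature tensor has bounded covariant derivatives of each order $\geq0$. Equivalently, each point is the center of a chart onto a fixed Euclidean ball in which the metric, its inverse, and its derivatives have uniform bounds. Such an $N$ is a uniform manifold. We fix a finite radius $r_N$ less than half of the injectivity radius, and use normal coordinates on balls of radius at most $r_N$.

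A family of smooth embeddings $u_i$ between open subsets of such $d$-manifolds is \emph{$C^\infty$-bounded on the sets $S_i$} if $(Du_i)^{-1}$ and the derivatives of $u_i$ of each positive order are bounded on $S_i$, independently of $i$.

\begin{proposition}\label{prop:bg}
Let $d\geq5$.
\begin{enumerate}[(a)]
\item Let $X$ be a uniform $d$-manifold with a smooth structure. Then $X$ has a smooth Riemannian metric $g$ of bounded geometry such that the identity $X\to(X,g)$ is uniform.
\item Let $h_0\colon N'\to N$ be a uniform diffeomorphism between $d$-manifolds of bounded geometry, and let $\e>0$. Then there is a $C^\infty$-bounded diffeomorphism $h\colon N'\to N$ within distance $\e$ of $h_0$.
\end{enumerate}
\end{proposition}

In (a), no quantitative relation between the smooth structure and the metric is assumed. We will use the following elementary facts.

\begin{remark}\label{rem:uniform}
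Let $X$ and $X'$ be uniform $d$-manifolds.
\begin{enumerate}
\item For each $\e>0$, the $\e$-separated subsets of the balls $\cB(x,\rho)$ have bounded cardinality. Hence an $\e$-separated subset of $X$ can be divided into finitely many $\rho$-separated classes.
\item Let $u_i\colon U_i\to X'$ be a uniform family of embeddings of open subsets of $X$. For each $\e>0$ there is $\e'>0$ such that $u_i(U_i^\e)\subset u_i(U_i)^{\e'}$.
\end{enumerate}
To see (2), assume $\e\leq\rho$ and let $x\in U_i^\e$. The set $u_i(B(x,\e))$ is open. By compactness of $\cB(x,\e)$, its boundary lies in the image of the sphere of radius $\e$, so it has distance at least some fixed $\eta>0$ from $u_i(x)$. Thus $u_i(U_i)$ contains every connected set through $u_i(x)$ of diameter less than $\eta$. This proves (2) when $X'=\R^d$. Applied to the charts of $X'$, that case shows that nearby points of $X'$ are joined by paths of uniformly small diameter, which gives (2) in general.
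\end{remark}

\subsection{A local version}

\begin{lemma}\label{lem:local}
Let $d\geq5$ and $\e>0$. For $i\in\N$, let $O_i\subset U_i$ be open subsets of a fixed ball of $\R^d$. Let $u_i$ be a uniform family of smooth embeddings of the sets $U_i$ into a fixed ball of $\R^d$ that is $C^\infty$-bounded on the sets $O_i$. Then there is a uniform family of diffeomorphisms $v_i$ of $\R^d$, supported in $U_i^{2\e}$ and moving points less than $\e$, such that $u_i\circ v_i$ is $C^\infty$-bounded on the sets $U_i^{3\e}\cup O_i^\e$.
\end{lemma}

\begin{proof}
We are free to divide the family into finitely many parts and treat each separately. Approximating by unions of cubes from a fine grid, we may therefore assume that there are compact sets $K,S,A$ and open sets $U,O$, independent of $i$, with
\[ U_i^{3\e}\subset K\subset\operatorname{int}S\subset S\subset U\subset U_i^{2\e}
\qquad\text{and}\qquad O_i^\e\subset A\subset O\subset O_i. \]
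By the Arzel\`a--Ascoli theorem and uniformity, the maps $u_i|_U$ have compact closure in the space of topological embeddings of $U$. On $O\cap U$, the members of this closure are smooth embeddings, and their convergence is locally smooth. Dividing again, we may assume that all $u_i|_U$ lie in an arbitrarily small closed neighborhood of one member $u$ of the closure.

The maps $u_i^{-1}\circ u$ are then defined and close to the identity near $S$, and they are $C^1$-close to the identity on a fixed neighborhood of $A\cap S$. Cutting them off with a bump function, we get a $C^\infty$-bounded family of diffeomorphisms $w_i'$ of $\R^d$, supported in $O\cap U$ and $C^1$-close to the identity, such that $u_i':=u_i\circ w_i'$ equals $u$ on a fixed neighborhood of $A\cap S$.

Apply Theorem \ref{thm:EK} to the embeddings $(u_i')^{-1}\circ u$ of $\operatorname{int}S$. We obtain homeomorphisms $w_i$ of $\R^d$, close to the identity, such that
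\begin{align*}
u_i'\circ w_i&=u &&\text{on a fixed neighborhood $K'$ of $K$},\\
w_i&=\id &&\text{on a fixed neighborhood of $A\cup\overline{\R^d\setminus S}$}.
\end{align*}
By the continuity in that theorem, the $w_i$ lie in a compact set of homeomorphisms. In particular, they form a uniform family.

It remains to restore smoothness. Let $\Sigma_i$ be the pullback by $w_i$ of the standard smooth structure. Near $K$ it is the pullback by $u$ of the standard structure, and near $A\cup\overline{\R^d\setminus S}$ it is standard. So all the $\Sigma_i$ agree near a fixed closed polyhedral neighborhood $D$ of $K\cup A\cup\overline{\R^d\setminus S}$. We may assume that $w_i^{-1}(K)\subset D\cap K'$.

By Theorem \ref{thm:KS}(b), after one more division all the $\Sigma_i$ are equivalent rel $D$ to a single one, $\Sigma_{i_0}$. Choose diffeomorphisms $e_i\colon(\R^d,\Sigma_{i_0})\to(\R^d,\Sigma_i)$ that fix $D$, are close to the identity, and converge uniformly to the identity as $i\to\infty$. They form a uniform family. Set
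\[ v_i=w_i'\circ w_i\circ e_i\circ w_{i_0}^{-1}. \]
This is a uniform family of diffeomorphisms for the standard structure, supported in $U$ and close to the identity. On $K$ we have $u_i\circ v_i=u\circ w_{i_0}^{-1}=u_{i_0}'$, and on $A$ we have $u_i\circ v_i=u_i'$. The required bounds follow.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bg}}

A countable uniform family of smooth charts $\phi_b\colon U_b\to\R^d$ on $X$ is a \emph{bounded system} if the images lie in a fixed ball, the transition maps are $C^\infty$-bounded, and the domains can be divided into finitely many classes of pairwise disjoint sets. The domains need not cover $X$.

\begin{lemma}\label{lem:system}
Let $\{\phi_b\}$ be a bounded system on a smooth uniform $d$-manifold $X$, $d\geq5$. Let $f$ be a uniform smooth embedding of an open set containing $\bigcup_bU_b$ into a $d$-manifold $N$ of bounded geometry, with $\diam f(U_b)\leq r_N/2$ for all $b$. For each $\e>0$ there is a uniform diffeomorphism $v$ of $X$, supported in $\bigcup_bU_b$ and moving points less than $\e$, such that $f\circ v\circ\phi_b^{-1}$ is $C^\infty$-bounded on the sets $\phi_b(U_b^\e)$.
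\end{lemma}

\begin{proof}
Say that $f$ is \emph{good} on an open set $G$ if $f\circ\phi_b^{-1}$ is $C^\infty$-bounded on the sets $\phi_b(G\cap U_b)$. Since the transition maps are $C^\infty$-bounded, it is enough to check the bounds in one chart at each point.

Suppose that $f$ is good on $G$. Fix $\e'>0$ and one class of domains. For $b$ in this class, apply Lemma \ref{lem:local} to $u_b=f\circ\phi_b^{-1}$, read in normal coordinates, with $O_b=\phi_b(G\cap U_b)$ and with a parameter $\e''$ much smaller than $\e'$. By Remark \ref{rem:uniform}(2), the support of $\phi_b^{-1}\circ v_b\circ\phi_b$ lies at a definite distance from $X\setminus U_b$. These maps therefore combine to a uniform diffeomorphism $v'$ of $X$, which moves points less than $\e'$.

By the same remark, $f\circ v'$ is good on the union of the sets $U_b^{\e'}$ of this class. It is also good on $G^{\e'}$. Indeed, near a point outside the support of $v'$ nothing has changed. If $x\in G^{\e'}\cap U_b$ lies in the support, then $B(\phi_b(x),2\e'')$ lies in $\phi_b(U_b)$, and its preimage lies in $B(x,\e')\subset G$. Hence $\phi_b(x)\in O_b^{\e''}$.

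Start with $G=\emptyset$ and repeat this once for each class, taking $\e'$ sufficiently small each time.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bg}]
For (b), take a bounded system of normal coordinates on small balls of $N'$, such that the concentric balls of half the radius cover $N'$. Apply Lemma \ref{lem:system} to $f=h_0$, and set $h=h_0\circ v$.

We turn to (a). By Remark \ref{rem:uniform}(2), there is $r\in(0,\rho/10)$ such that the given chart at $x$ maps $\cB(x,10r)$ into an open Euclidean ball contained in its image. Let $\{x_a\}$ be a maximal $r$-separated subset of $X$, indexed by positive integers. By Theorem \ref{thm:KS}(a), there is a smooth chart $\phi_a$, defined near $\cB(x_a,10r)$, within distance $1/a$ of the given chart at $x_a$. Because these errors tend to zero, the restrictions of the $\phi_a$ to the balls $U_a=B(x_a,4r)$ form a uniform family. Divide the centers into finitely many $10r$-separated classes.

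Suppose that the charts in the first few classes form a bounded system. The charts $\phi_a$ of the next class define a uniform embedding $f$ of $\bigcup_aU_a$ into a disjoint union of copies of $\R^d$. Apply Lemma \ref{lem:system} to $f$ and to the restrictions of the earlier charts $\phi_b$ to the sets $U_a\cap U_b$. Replace $\phi_a$ by $\phi_a\circ v$, and decrease the radii of all the balls by $2\e$. The bounded system now includes the new class. If $\e$ is small enough, then after finitely many steps we have a bounded system of charts on all the balls $B(x_a,3r)$.

Choose smooth functions $0\leq\beta_a\leq1$, supported in $B(x_a,3r)$ and equal to $1$ on $B(x_a,2r)$, whose derivatives in these charts are uniformly bounded. Let $g=\sum_a\beta_a\,\phi_a^*g_{\R^d}$. In the chart $\phi_a$ on $B(x_a,2r)$, this metric dominates the Euclidean metric and is bounded together with its derivatives. Every point of $X$ is the center of a Euclidean ball of fixed radius in one of these charts. Hence $g$ is complete and has bounded geometry, and the identity $X\to(X,g)$ is uniform.
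\end{proof}

\section{From small diameters to small derivatives}\label{sec:torus}

This section contains the main step. Throughout, $\kappa=2d$.

\begin{proposition}\label{prop:torus}
Let $N$ and $N'$ be $d$-manifolds of bounded geometry. There is $\mu>0$, depending only on $d$ and on the bounds for their geometry, with the following property. If $h\colon N'\to N$ is a $C^\infty$-bounded diffeomorphism and
\begin{equation}\label{eq:osc}
\diam h(B(x,1))\leq\mu\quad\text{for all $x\in N'$},
\end{equation}
then there is a bi-Lipschitz diffeomorphism
\[ \Phi=(\Phi^1,\Phi^2)\colon N'\times\R^\kappa\to N\times\R^\kappa, \]
at bounded distance from $h\times\id$, such that $\|D_x\Phi^1(x,y)\|\leq\frac14$ for all $(x,y)$.
\end{proposition}

The bi-Lipschitz constant of $\Phi$ depends on the derivatives of $h$. What matters is that $\mu$ does not.

\begin{lemma}\label{lem:immersion}
A $d$-manifold $N$ of bounded geometry admits a bounded smooth map $\iota\colon N\to\R^\kappa$, with bounded derivatives of each order, such that $|D\iota(\xi)|\geq c|\xi|$ for all tangent vectors $\xi$. The bounds and the constant $c>0$ depend only on $d$ and on the bounds for the geometry of $N$.
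\end{lemma}

\begin{proof}
Cover $N$ by normal coordinate balls $B_a$ of a fixed radius whose doubles fall into finitely many classes of disjoint sets. Start with $\iota=0$, and suppose that the lower bound holds on the balls of the first few classes. For $B_a$ in the next class, add to $\iota$ the map given in coordinates by $\beta(x)A_ax$. Here $\beta$ is a bump function supported in $2B_a$ and equal to $1$ on $B_a$, and $A_a$ is a $\kappa\times d$ matrix with $\|A_a\|\leq\e$. If $\e$ is small, the earlier lower bound persists with half the constant.

The matrices of rank less than $d$ form an algebraic set of codimension $d+1$. Within a bounded region, its $\eta$-neighborhood has measure $O(\eta^{d+1})$. Since $D\iota$ is Lipschitz and $B_a$ is covered by $O(\eta^{-d})$ balls of radius $\eta$, the matrices $A$ with $\|A\|\leq\e$ for which $D\iota(x)+A$ has a singular value below $\eta$ at some $x\in B_a$ form a set of measure $O(\eta)$. For small $\eta$, independent of $a$, we can choose $A_a$ outside this set.
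\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:torus}]
In this proof, $C$ denotes constants that depend only on $d$ and on the bounds for the geometry, and not on $h$ or $\mu$.

\emph{Step 1: Auxiliary maps.} Let $\iota\colon N\to\R^\kappa$ and $\iota'\colon N'\to\R^\kappa$ be given by Lemma \ref{lem:immersion}. For $q\in N$ and $w\in\R^\kappa$ near $\iota(q)$, let $P_q(w)\in N$ be the point near $q$ whose image under $\iota$ is closest to $w$. By the tubular neighborhood theorem, there is $\delta\in(0,\frac14)$, depending only on the geometry, such that the following hold when $|w-\iota(q)|<\delta$.
\begin{enumerate}[(P1)]
\item The point $P_q(w)$ is defined, lies in $B(q,1)$, and is locally independent of $q$. The maps $P_q$ have uniformly bounded derivatives, and $P_q(\iota(q))=q$.
\item If $\dist(q,q')<\delta$, then $DP_q(w)\circ D\iota(q')$ has an inverse of norm at most $C$.
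\end{enumerate}
Define $P'_x$ in the same way for $N'$, with the same $\delta$.

Let $\T=\R^\kappa/\Z^\kappa$. We identify the ball $\{|s|<\delta\}$ of $\T$ with the corresponding ball of $\R^\kappa$. The punctured torus is open and parallelizable, so it can be immersed in $\R^\kappa$ \cite{Hirsch}. Hence there is a smooth map $\psi\colon\T\to\R^\kappa$ such that
\begin{equation}\label{eq:psi}
\|D\psi(s)^{-1}\|\leq C\quad\text{whenever $|s|\geq\delta/4$}.
\end{equation}
Let $\chi\colon\T\to[0,1]$ be smooth, supported in $\{|s|<\delta\}$, and equal to $1$ on $\{|s|\leq\delta/2\}$.

Average the values of $\iota\circ h$ on a net, using a partition of unity with bounded derivatives. By \eqref{eq:osc}, this gives a smooth map $f\colon N'\to\R^\kappa$, with bounded derivatives of each order, such that
\begin{equation}\label{eq:f}
|f-\iota\circ h|+\|Df\|\leq C\mu.
\end{equation}

\emph{Step 2: A path of maps $N'\times\T\to N$.} For $\tau,\theta\in[0,1]$ and $c\geq0$, set $f_\theta=(1-\theta)\,\iota\circ h+\theta f$ and
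\begin{align*}
z(x,s)&=P'_x\big(\iota'(x)+\tau s\big)\qquad\text{for $|s|<\delta$},\\
W(x,s)&=(1-\chi(s))f_\theta(x)+\chi(s)\,\iota\big(h(z(x,s))\big)+c\,\psi(s),\\
\pi(x,s)&=P_{h(x)}\big(W(x,s)\big).
\end{align*}
Let $c_1=C_1\mu$, where $C_1$ is chosen below. We move $(\tau,\theta,c)$ along the three segments
\[ (0,0,0)\longrightarrow(0,0,c_1)\longrightarrow(0,1,c_1)\longrightarrow(1,1,c_1), \]
and denote the resulting maps by $\pi_t$, $0\leq t\leq3$. Since $z(x,s)\in B(x,1)$, we have
\[ |W(x,s)-\iota(h(x))|\leq C(1+C_1)\mu. \]
So the maps $\pi_t$ are defined once $\mu$ is small in terms of $C_1$ and $\delta$. We also require $\mu<\delta$. Note that $z=x$ when $\tau=0$, and that $\pi_0(x,s)=h(x)$.

\emph{Step 3: Each $\pi_t$ is a submersion.} We show that $D\pi_t$ has a right inverse whose norm is bounded independently of $t$ and of the point. This bound may depend on $h$ and $\mu$. By (P1) and (P2),
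\begin{equation}\label{eq:z}
\|(D_xz)^{-1}\|\leq C\quad\text{and}\quad\|D_sz\|\leq C\tau.
\end{equation}
There are two cases.

\emph{Case 1.} Suppose that $|s|<\delta/2$ or that $t\leq1$. Then $W=\iota(h(z))+c\psi(s)$ near the point, where for $t\leq1$ we read $z=x$ for all $s$. Therefore
\[ D_x\pi_t=DP_{h(x)}(W)\circ D\iota(h(z))\circ Dh(z)\circ D_xz. \]
This has a bounded inverse, by (P2), \eqref{eq:z}, and the $C^\infty$-boundedness of $h$.

\emph{Case 2.} Suppose that $|s|\geq\delta/2$ and $t>1$. Then $c=c_1$, and either $\tau=0$ or $\theta=1$. Given $\dot s\in\R^\kappa$, set $\dot x=-(D_xz)^{-1}D_sz\,\dot s$ if $|s|<\delta$, and $\dot x=0$ otherwise. Where it is defined, $z$ is stationary in the direction $(\dot x,\dot s)$. So the derivative of $W$ in this direction is
\[ \dot W=c_1D\psi(s)\dot s+(1-\chi(s))Df_\theta(x)\dot x+\big(D\chi(s)\dot s\big)\big(\iota(h(z))-f_\theta(x)\big). \]
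If $\tau=0$, then $\dot x=0$. If $\theta=1$, then $|Df_\theta\,\dot x|\leq C\mu|\dot s|$ by \eqref{eq:f} and \eqref{eq:z}. The last term is at most $C\mu|\dot s|$ by \eqref{eq:osc} and \eqref{eq:f}. In view of \eqref{eq:psi}, we can fix $C_1$, depending only on the geometry, so that $|\dot W|\geq\mu|\dot s|$. Thus $DW$ has a bounded right inverse. By (P2), so does $DP_{h(x)}(W)$, and hence so does $D\pi_t$.

\emph{Step 4: The diffeomorphism.} Regard the $\pi_t$ as periodic maps on $N'\times\R^\kappa$. By Step 3, the time-dependent vector field
\[ V_t=-(D\pi_t)^*\big(D\pi_t\,(D\pi_t)^*\big)^{-1}\partial_t\pi_t \]
is bounded and has bounded first derivatives, on each of the three segments. Its flow from time $0$ to time $3$ is therefore a bi-Lipschitz diffeomorphism $\Theta$ of $N'\times\R^\kappa$ at bounded distance from the identity. Since $\partial_t\pi_t+D\pi_t(V_t)=0$, we have $\pi_3\circ\Theta=\pi_0$. Define
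\[ \Phi(x,y)=(h\times\id)\big(\Theta^{-1}(x,\,y-\iota'(x))\big). \]
Since $\iota'$ is bounded and Lipschitz, $\Phi$ is a bi-Lipschitz diffeomorphism at bounded distance from $h\times\id$. Its first component is
\[ \Phi^1(x,y)=\pi_3(x,\,y-\iota'(x)). \]

Now fix $y$, and let $s=s(x)\in\T$ be the class of $y-\iota'(x)$. Where $|s|<\delta$, the point $\iota'(x)+s$ belongs to $y+\Z^\kappa$, so it is locally constant in $x$. Since $\tau=1$, property (P1) shows that $z(x,s(x))$ is locally constant as well. Hence no derivative of $h$ appears in $D_x\Phi^1$, and
\[ \|D_x\Phi^1\|\leq C\big(\|Df\|+\|D\chi\|\,|\iota(h(z))-f|+c_1\big)\leq C(1+C_1)\mu. \]
This is at most $\frac14$ when $\mu$ is small.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:global}}\label{sec:proof}

Both theorems follow from the next one. If $X$ is a metric space, $2^jX$ denotes the same space with all distances multiplied by $2^j$. In Theorem \ref{thm:abstract} and its proof, products carry the sum of the metrics.

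\begin{theorem}\label{thm:abstract}
Let $X$ be a smooth $d$-manifold, $d\geq5$, with a metric such that $\bigsqcup_{j\geq0}2^jX$ is a uniform manifold. Then there are a Riemannian metric $g_0$ of bounded geometry on $X$, for which the identity $X\to(X,g_0)$ is uniform, a homeomorphism
\[ F\colon X\times\R^{2d}\to(X,g_0)\times\R^{2d}, \]
and constants $\alpha\in(0,1]$ and $H\geq1$ such that
\begin{align}
\dist(F(p),F(q))&\leq H\dist(p,q)^\alpha &&\text{if $\dist(p,q)\leq1/H$},\label{eq:upper}\\
\dist(F(p),F(q))&\geq H^{-1}\min\{1,\dist(p,q)\}^{1/\alpha} &&\text{for all $p,q$}.\label{eq:lower}
\end{align}
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:bg}(a) to $\bigsqcup_j2^jX$, and call the resulting Riemannian metric $\mathbf g$. Let $\mu$ be the constant of Proposition \ref{prop:torus} for the geometric bounds of $\mathbf g$. For an integer $L\geq1$ to be chosen, let $\lambda=2^{-L}$, let $g_j$ be the restriction of $\mathbf g$ to the summand $2^{jL}X$, and let $N_j=(X,g_j)$.

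The identity map to the Riemannian metric is uniform, and Riemannian distance is a length metric. Hence there are constants $c>0$ and $C(T)$, independent of $j$ and $L$, such that
\begin{align}
\dist(x,x')\leq c\lambda^j\quad&\text{implies}\quad\dist_{g_j}(x,x')\leq1,\label{eq:comp1}\\
\dist_{g_j}(x,x')\leq T\quad&\text{implies}\quad\dist(x,x')\leq C(T)\lambda^j.\label{eq:comp2}
\end{align}
By \eqref{eq:comp2}, a unit ball of $N_{j+1}$ has diameter at most $C(2)\lambda$ in $2^{jL}X$. Using uniformity once more, we fix $L$ so large that every unit ball of $N_{j+1}$ has diameter at most $\mu/2$ in $N_j$.

The identity maps $N_{j+1}\to N_j$ form a uniform diffeomorphism from $\bigsqcup_{j\geq1}N_j$ to $\bigsqcup_{j\geq0}N_j$. By Proposition \ref{prop:bg}(b), it is within distance $\mu/4$ of a $C^\infty$-bounded diffeomorphism, and the latter satisfies \eqref{eq:osc}. Proposition \ref{prop:torus} now gives a constant $A\geq1$ and $A$-bi-Lipschitz diffeomorphisms
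\[ \Phi_j=(\Phi_j^1,\Phi_j^2)\colon N_{j+1}\times\R^{2d}\to N_j\times\R^{2d},\qquad j\geq0, \]
with $\|D_x\Phi_j^1\|\leq\frac14$. We may assume that each $\Phi_j$ moves points by at most $A$ in the metric of its target.

Next we rescale the Euclidean factor. Let $\sigma=\min\{\lambda,(4A)^{-2}\}$, and define on $X\times\R^{2d}$
\begin{align*}
d_j\big((x,t),(x',t')\big)&=\dist_{g_j}(x,x')+4A\sigma^{-j}|t-t'|,\\
\Psi_j(x,t)&=\big(\Phi_j^1(x,\sigma^{-j-1}t),\ \sigma^{j+1}\Phi_j^2(x,\sigma^{-j-1}t)\big).
\end{align*}
Consider a tangent vector $(\dot x,\dot t)$. Write $|\dot x|$ for the $g_{j+1}$-length of $\dot x$, and set $\dot y=\sigma^{-j-1}\dot t$. The $d_{j+1}$-length of the vector is $|\dot x|+4A|\dot y|$, while the $d_j$-length of its image under $D\Psi_j$ is at most
\[ \tfrac14|\dot x|+A|\dot y|+4A^2\sigma\big(|\dot x|+|\dot y|\big)\leq\tfrac12\big(|\dot x|+4A|\dot y|\big). \]
Therefore, for some $Q\geq2$ independent of $j$,
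\begin{equation}\label{eq:contract}
Q^{-1}d_{j+1}(p,q)\leq d_j(\Psi_j(p),\Psi_j(q))\leq\tfrac12d_{j+1}(p,q),\qquad d_j(\Psi_j(p),p)\leq Q.
\end{equation}

For $i\geq j$, let $F_{j,i}=\Psi_j\circ\dots\circ\Psi_{i-1}$, with $F_{j,j}=\id$. By \eqref{eq:contract},
\[ d_j(F_{j,i+1}(p),F_{j,i}(p))\leq2^{j-i}Q. \]
Since $d_j$ is complete, the maps $F_{j,i}$ converge uniformly as $i\to\infty$ to a continuous map $F_j$ with $d_j(F_j(p),p)\leq2Q$. Let $F=F_0$. Then $F=F_{0,j}\circ F_j$, and so
\begin{equation}\label{eq:twosided}
Q^{-j}\big(d_j(p,q)-4Q\big)\leq d_0(F(p),F(q))\leq2^{-j}\big(d_j(p,q)+4Q\big)\quad\text{for all $j\geq0$}.
\end{equation}

Since $\sigma\leq\lambda$, by \eqref{eq:comp1} and \eqref{eq:comp2} there are $c',C'>0$ such that $d_j(p,q)\leq2$ when $\dist(p,q)\leq c'\sigma^j$, and $d_j(p,q)\geq4Q+1$ when $\dist(p,q)\geq C'\lambda^j$. Take in \eqref{eq:twosided} the largest $j$ satisfying the first condition. This gives \eqref{eq:upper} with exponent $\log2/\log(1/\sigma)$. The smallest $j$ satisfying the second condition gives \eqref{eq:lower} with exponent $\log Q/\log(1/\lambda)$. Both inequalities then hold for a sufficiently small $\alpha$ and large $H$.

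Finally, $F$ is continuous and injective, so it is open. It moves points a bounded distance in the complete metric $d_0$, so it preserves components and is proper. Hence it is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that (i) implies (ii). Let $d=m+4$, so that $k=4+2d$, and let $\mathcal M$ and $c_0$ be as in Section \ref{sec:limits}. For $M\in\mathcal M$, let
\[ X_M=(M\times\R^4)\cap B(0,c_0). \]
Give $X_M$ the smooth structure defined by the chart $\phi_M$, and the restriction of the hyperbolic metric of the ball $B(0,c_0)\subset\R^{n+4}$. Its closed balls are compact.

Let $x\in X_M$ and $j\geq0$, and set $r=2^{-j}(c_0-|x|)/c_0\leq1$. The closed ball of radius $1/10$ about $x$ in $2^jX_M$ lies in the Euclidean ball $B(x,c_0r)$. On it, the metric of $2^jX_M$ is comparable to $|a-b|/(c_0r)$, with absolute constants. Moreover, $r^{-1}((M\times\R^4)-x)$ has the form $M'\times\R^4$ with $M'\in\mathcal M$. By Proposition \ref{prop:charts}, for every sequence $(M_\nu)$ in $\mathcal M$, the space $X=\bigsqcup_\nu X_{M_\nu}$ satisfies the hypothesis of Theorem \ref{thm:abstract}.

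Compose the resulting map with normal coordinates about the image of the origin in each summand. We find $T\geq2$ such that, for every $M$ in the sequence, there is an open embedding $F$ of $(M\times\R^k)\cap B(0,1/T)$ into $\R^{m+k}$ with
\[ T^{-1}|a-b|^{T}\leq|F(a)-F(b)|\leq T|a-b|^{1/T}. \]
This property persists when $T$ increases. Since the sequence was arbitrary, a single $T=T(m,n,C)$ works for all $M\in\mathcal M$. As $m\leq n$, we may take $T$ to depend only on $C$ and $n$.

If now $M$ is $(C,R)$-LLC, $x\in M$, and $r<R/T$, then $(Tr)^{-1}(M-x)\in\mathcal M$. Rescaling, and translating in $\R^k$, we obtain \eqref{eq:holder} on every ball of radius $r$ in $M\times\R^k$, with constants that depend only on $T$.

Conversely, assume (ii). Let $E=M\times\R^k$, let $p=(x,0)\in E$, and let $F$ be a chart on $E\cap B(p,r)$ satisfying \eqref{eq:holder}. As in Remark \ref{rem:uniform}, the image of $F$ contains the ball of radius $H^{-1}2^{-1/\alpha}$ about $F(p)$. This ball contains $F(E\cap B(p,cr))$ for some $c=c(\alpha,H)>0$. So $E\cap B(p,cr)$ contracts in $E\cap B(p,r)$. Projecting the contraction to $M$, we get (i).
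\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
By Assouad's theorem \cite{Assouad}, the square root of the metric of $M$ embeds bi-Lipschitzly in some $\R^n$. This change of metric is bi-H\"older and preserves the LLC condition. After scaling, we may therefore assume that $M$ is a compact $(C,1)$-LLC subset of $\R^n$.

Identify $M$ with $M_0$ by a homeomorphism, and give $X=M\times\R^4$ the smooth structure of $M_0\times\R^4$. By Proposition \ref{prop:charts}, Theorem \ref{thm:abstract} applies to $X$ with $d=m+4$. It gives a bi-H\"older homeomorphism from $M\times\R^{2m+12}$ onto $(X,g_0)\times\R^{2d}$. Since $M$ is compact, the identity from $(X,g_0)$ to the Riemannian product $M_0\times\R^4$ is a uniform diffeomorphism. By Proposition \ref{prop:bg}(b), these two manifolds are bi-Lipschitz equivalent, and the theorem follows.
\end{proof}

\begin{remark}
As in Reifenberg's theorem, the coordinates can be made ambient, here at the cost of further codimension. This is a standard trick of Klee. Let $F$ be a chart on $S=(M\times\R^k)\cap B(p,r)$ from Theorem \ref{thm:main}, and extend $F$ and $F^{-1}$ to bounded H\"older maps $\tilde F\colon\R^{n+k}\to\R^{m+k}$ and $\tilde G\colon\R^{m+k}\to\R^{n+k}$. The shear $(a,u)\mapsto(a,u+\tilde F(a))$, followed by the shear $(a,u)\mapsto(a-\tilde G(u),u)$, is a bi-H\"older homeomorphism of $\R^{n+k}\times\R^{m+k}$. It carries $S\times\{0\}$ onto an open subset of the plane $\{0\}\times\R^{m+k}$.
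\end{remark}

\end{document}
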